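\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\def\k{\varepsilon}
\def\pa{\partial}
\def\R{\mathbb R}
\def\CH{\mathcal H}
\def\SO{\mathcal O}
\def\vv{\mathbf v}
\def\uL{\underline L}

\title{Naked singularities in the Einstein-Euler system:\\ the full range of sound speeds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Guo, Had\v zi\'c and Jang proved that the Einstein-Euler system with equation of state $P=\k\rho$ admits naked singularities when $\k>0$ is sufficiently small. We remove the smallness assumption. For every $0<\k<1$ we construct infinitely many real-analytic self-similar imploding solutions, and from each of them smooth asymptotically flat Cauchy data on $\R^3$ whose maximal development has a curvature singularity and an incomplete future null infinity. The range is sharp: when $\k=1$, no smooth radially symmetric solution, self-similar or not, has a visible implosion at the centre.

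The profiles arise from a winding argument near the singular static solution. They are made asymptotically flat by solving backwards from the Cauchy horizon. The result for $\k=1$ rests on the monotonicity of the velocity potential.
\end{abstract}

\tableofcontents

\section{Introduction}

A self-gravitating perfect fluid is described by a four-dimensional Lorentzian manifold $(\mathcal M,g)$, an energy density $\rho>0$, a pressure $P$, and a future-directed velocity field $u$. In units with $4\pi G=1$ they satisfy the Einstein-Euler system
\begin{equation}\label{E:EE}
\mathrm{Ric}-\tfrac12\mathcal R g=2T,\qquad \operatorname{div}T=0,\qquad g(u,u)=-1,
\end{equation}
where $T=(\rho+P)u^\flat\otimes u^\flat+Pg$. We work with the linear equation of state
\begin{equation}\label{E:EOS}
P=\k\rho,\qquad 0<\k\le1 .
\end{equation}
The speed of sound is $\sqrt\k$. The value $\k=\frac13$ describes radiation, and $\k=1$ is the stiff fluid, in which sound travels at the speed of light. Since
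\begin{equation}\label{E:RIC}
\mathrm{Ric}_{\alpha\beta}\mathrm{Ric}^{\alpha\beta}=4(1+3\k^2)\rho^2,
\end{equation}
blow-up of the density is a curvature singularity for every $\k$. All solutions in this paper are radially symmetric, with area radius $r$ and Hawking mass $m$. A solution is \emph{self-similar} if it admits a vector field $\xi$ with $\mathcal L_\xi g=2g$.

We use the notion of naked singularity of \cite{Ch99} and \cite[Definition 1.1]{RSR}. Let $C$ be a complete outgoing null cone in the maximal development of asymptotically flat data. Let $L$ be its affinely parametrised generator, and let $\uL$ be the ingoing radial null vector with $g(L,\uL)=-1$. Future null infinity is \emph{incomplete} if the maximal geodesics with initial velocity $\uL$ have uniformly bounded affine length along some sequence of starting points that tends to infinity on $C$.

For dust ($\k=0$), naked singularities were exhibited by Christodoulou \cite{Ch84}. For positive pressure they were found numerically by Ori and Piran \cite{OP}. Guo, Had\v zi\'c and Jang \cite{GHJ} gave the first proof. For all sufficiently small $\k>0$ they constructed the relativistic Larson-Penston solution and flattened it by solving a characteristic initial value problem. That solution is not expected to work for larger $\k$: according to \cite{OP}, it is naked only for $\k\lesssim0.0105$. We use a different family of profiles, which is available whenever sound is slower than light.

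\begin{theorem}[Self-similar profiles]\label{T:SS}
Let $0<\k<1$. There is an infinite sequence of radially symmetric, real-analytic, self-similar solutions of \eqref{E:EE}--\eqref{E:EOS} with $\rho>0$ and $2m/r<1$. The $n$-th solution has a regular centre, along which
\[
\rho=D_n\,t^{-2},\qquad 0<D_1<D_2<\dots\to\infty,
\]
where $t<0$ is proper time. It is analytic across the backward sound cone and the backward light cone of the singular point $\SO=\{t=0,\,r=0\}$. It is also analytic across an outgoing null cone $\CH$ which emanates from $\SO$ and reaches $r=\infty$.
\end{theorem}

These solutions have infinite mass. Our main theorem realises each of them in the evolution of an isolated system.

\begin{theorem}[Existence of naked singularities]\label{T:MAIN}
Let $0<\k<1$, $n\ge1$ and $\alpha>3$. There are smooth radially symmetric Cauchy data on $\R^3$ for \eqref{E:EE}--\eqref{E:EOS}, with $\rho>0$, such that the following hold.
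\begin{enumerate}
\item[(a)] The data are asymptotically flat. For large $r$ the induced metric is $(1-2m/r)^{-1}dr^2+r^2g_{\mathbb S^2}$ with $m=M+O(r^{3-\alpha})$ and $M>0$, the second fundamental form is $O(r^{1-\alpha})$, and $\rho=O(r^{-\alpha})$. The same bounds hold after any number of applications of $r\pa_r$.
\item[(b)] The maximal future development is smooth and satisfies $2m/r<1$. Near a singular point $\SO$ it coincides with the $n$-th solution of Theorem~\ref{T:SS}. In particular, the curvature scalar \eqref{E:RIC} blows up at $\SO$.
\item[(c)] Future null infinity is incomplete. The solution extends smoothly across the Cauchy horizon, which is the outgoing null cone of $\SO$.
\end{enumerate}
\end{theorem}

To discuss the endpoint $\k=1$ we isolate the local feature of these singularities. Neither self-similarity nor asymptotic flatness enters the definition.

\begin{definition}\label{D:VIS}
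A smooth radially symmetric solution with $\rho>0$ has a \underline{visible implosion} if it contains a region
\[
\mathcal Q=\{-1\le p<0,\ p\le q\le1\}
\]
with the following properties. The functions $p,q$ are null coordinates that increase to the future, $\{p=q\}$ is the regular centre, and
\begin{enumerate}
\item[(i)] $\pa_qr>0$ in $\mathcal Q$ and $\inf_p r(p,1)>0$;
\item[(ii)] $\rho$ is unbounded in $\mathcal Q\cap\{q\le0\}$.
\end{enumerate}
\end{definition}

Condition (ii) says that the density blows up at the point $(0,0)$. Condition (i) says that light emitted from the centre arbitrarily close to that point still reaches a fixed positive radius.

\begin{theorem}[The sharp range]\label{T:SHARP}
Let $0<\k\le1$. The system \eqref{E:EE}--\eqref{E:EOS} has a solution with a visible implosion if and only if $\k<1$.
\end{theorem}

Corollary~\ref{C:STIFF} gives the global form of the negative statement: a central implosion of a stiff fluid cannot make null infinity incomplete.

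To our knowledge, \cite{GHJ} is the only previous existence proof with positive pressure; see the recent account in \cite{LLZ}. Naked singularities of finite regularity are known for the scalar field \cite{Ch94} and in vacuum \cite{RSR}.

Our profiles are relativistic counterparts of the oscillating Newtonian solutions of Hunter \cite{Hu}. Relativistic solutions of this type have been studied numerically \cite{OP,FH,EC} and by a formal expansion in large dimension \cite{CP}. The numerical work \cite{FH}, as reviewed in \cite{CC}, suggested that the analytic naked solutions are finite in number and disappear for large $\k$. Theorem~\ref{T:SS} shows that this is not the case.

The closest work in method is that of Sandine \cite{Sa1,Sa2}. He constructed infinitely many Hunter solutions of the Euler-Poisson system by matching a rescaled static star to an oscillating perturbation of the singular static solution. We take this mechanism from him, and implement it by a phase-space argument instead of matched asymptotics. The spiralling of relativistic static stars towards the singular solution of \cite{MZ} is classical \cite{Cha,Co}. Truncating a profile near its Cauchy horizon follows \cite{Ch94,GHJ}. For $\k=1$ we use Christodoulou's variables for the scalar field, and the last step of our argument is a version of his extension criterion \cite{Ch93}.

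We make no claim of stability or genericity, so Theorem~\ref{T:MAIN} does not contradict weak cosmic censorship for generic data. Instability of self-similar fluid singularities under rough non-symmetric perturbations is proved in \cite{LLZ}. For $\k=1$ we exclude visible implosions only; the fluid description may still break down in other ways, for instance through the vanishing of $\rho$.

\section{Methodology and outline}

\subsection{Formulation of the problem (Section~\ref{S:FORM})}

We take the velocity potential $\tau$ as time and the area radius as space coordinate. A single chart then covers the profile from the centre to beyond the Cauchy horizon. The self-similar equations become a polynomial system in which one unknown, $z$, records the causal character of the homothetic field. The centre is at $z=-\infty$, the sonic point at $z=-1/\sqrt\k$, the backward light cone at $z=-1$, and the Cauchy horizon at $z=1$. The next singular point of the system is $z=1/\sqrt\k$. It lies beyond the Cauchy horizon precisely when $\k<1$.

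The singular static solution is regular for all finite $z$. Hence a profile that stays close to it on a compact interval containing $[-1/\sqrt\k,1]$ is automatically naked.

\subsection{The sonic point and the centre (Sections~\ref{S:SONIC} and~\ref{S:CENTRE})}

The solutions that are analytic at the sonic point form a curve through the static solution. This remains true at the resonant values $\k=\frac13,\frac12,\frac35,\dots$. The solutions with a regular centre and large central density form a spiral around the static solution. The curve and the spiral meet infinitely often. Both facts follow from the negativity of the same discriminant, $\k^2-42\k-7$.

\subsection{Asymptotic flattening (Section~\ref{S:FLAT})}

We truncate the profile on the Cauchy horizon and solve towards the past. At bounded radii a thin strip suffices. At large radii gravity is weak, and the solution is close to a self-similar flow on Minkowski space which exists all the way back to the slice $t=0$. This leaves room for an asymptotically flat Cauchy surface.

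\subsection{The stiff fluid (Section~\ref{S:STIFF})}

For $\k=1$ the velocity potential solves the wave equation and is increasing in both null directions. Visibility forces it to be bounded. Monotonicity then makes its oscillation small near the singular point, and this excludes blow-up.

\section{The radially symmetric system and its self-similar reduction}\label{S:FORM}

Throughout Sections~\ref{S:FORM}--\ref{S:FLAT} we fix $0<\k<1$ and write
\[
\sigma=\sqrt\k,\qquad \kappa=\frac{2\k}{1+\k},\qquad \gamma=1-\kappa>0,\qquad \eta=\frac\kappa\gamma=\frac{2\k}{1-\k}.
\]

\subsection{Potential-area coordinates}

Given functions $\psi$, $U$ and $\Gamma>0$ of $(\tau,r)$, set
\begin{equation}\label{E:METRIC}
g=-e^{-2\psi}d\tau^2+\Gamma^{-2}\big(dr-Ue^{-\psi}d\tau\big)^2+r^2g_{\mathbb S^2},\qquad \rho=e^{2\psi/\kappa}.
\end{equation}
The vectors $e_0=e^\psi\pa_\tau+U\pa_r$ and $e_1=\Gamma\pa_r$ are orthonormal, and we take $u=e_0$. The Hawking mass is given by $2m/r=1+U^2-\Gamma^2$. The next lemma records the equations of Misner and Sharp \cite{MS} in this chart.

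\begin{lemma}\label{L:MS}
The triple $(g,\rho,u)$ solves \eqref{E:EE}--\eqref{E:EOS} in $\{r>0\}$ provided that
\begin{align}
e_0\psi&=-\k\,(\pa_rU+2U/r),\label{E:M1}\\
e_0U&=-\Gamma e_1\psi-m/r^2-\k r\rho,\label{E:M2}\\
e_0\Gamma&=-Ue_1\psi,\label{E:M3}\\
\pa_rm&=r^2\rho.\label{E:M4}
\end{align}
\end{lemma}

\begin{proof}
We have $[e_0,e_1]=-(e_1\psi)e_0-he_1$ for some function $h$. Thus $\nabla_{e_0}e_0=-(e_1\psi)e_1$, which is the momentum equation. Applying the commutator to $r$ and using \eqref{E:M3} gives $h=\pa_rU$, so \eqref{E:M1} is the energy equation. On the two-dimensional quotient, the Einstein equations read
\begin{equation}\label{E:HESS}
\nabla_a\nabla_br=\frac m{r^2}g_{ab}-r\big(T_{ab}-g_{ab}\,g^{cd}T_{cd}\big).
\end{equation}
The $00$, $01$ and $11$ components of \eqref{E:HESS} are \eqref{E:M2}, \eqref{E:M3} and \eqref{E:M4}. The angular equation follows from the contracted Bianchi identity, since $dr\ne0$.
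\end{proof}

Equations \eqref{E:M2} and \eqref{E:M3} imply
\begin{equation}\label{E:M5}
e_0m=-\k r^2\rho\,U .
\end{equation}

\subsection{The self-similar system}

Let a dot denote differentiation in an auxiliary parameter, and consider
\begin{align}
\dot z&=\gamma+z\big((1+\k\kappa)v+(1-\k)zb\big),\label{E:Z}\\
\dot v&=b-av^2,\label{E:V}\\
\dot\Omega&=\Omega\big(\k zb-(1+2\k+a)v\big),\label{E:OM}\\
a&=\Omega+b=\kappa(1-\k zv)+\k z^2b.\label{E:ALG}
\end{align}
By \eqref{E:ALG}, equation \eqref{E:Z} may also be written $\dot z=1+zv-a+z^2b$. We call a solution \emph{admissible} if $\Omega>0$, $|v|<1$ and $-1<zv<1/\k$.

\begin{lemma}\label{L:SS}
Given an admissible analytic solution of \eqref{E:Z}--\eqref{E:ALG}, define $\Gamma>0$, $w$, $\Theta$ and $\theta$ by
\[
\Gamma^{-2}=1-v^2+\frac{2\Omega(1-\k zv)}{1+\k},\quad
w=\frac{\Gamma^2\Omega(1+zv)}{1+\k},\quad
\Theta=\frac{w^{\kappa/2}}{\Gamma(1+zv)},\quad
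\theta=\frac{z\Theta}\gamma .
\]
Then $\dot\theta=\Theta>0$. Regard all these quantities as functions of $\theta=\tau/r^\gamma$, and put $\rho=w/r^2$ and $U=\Gamma v$. Then \eqref{E:METRIC} is an analytic solution of \eqref{E:EE}--\eqref{E:EOS} with $0<2m/r<1$ and homothetic field $\gamma\tau\pa_\tau+r\pa_r$. Moreover,
\begin{equation}\label{E:RAYS}
r(e_0+c\,e_1)\theta=\Gamma\Theta\,(1-cz)\qquad\text{for all }c\in\R .
\end{equation}
\end{lemma}

\begin{proof}
Direct differentiation gives
\begin{align*}
(1+zv)^{\textstyle\cdot}&=(1+zv)\big((1-a)v+zb\big),\\
(\Gamma^{-2})^{\textstyle\cdot}+2av\,\Gamma^{-2}&=2\Omega v\big(a-\k z^2b-\kappa(1-\k zv)\big)=0 .
\end{align*}
It follows that
\[
\dot\Gamma=av\Gamma,\quad \dot U=\Gamma b,\quad \dot w=\big((1+\k)zb-2\k v\big)w,\quad \dot\Theta=-\big((1+\k\kappa)v+(1-\k)zb\big)\Theta .
\]
The last identity and \eqref{E:Z} give $\dot\theta=\Theta$.

Since $e^\psi=w^{\kappa/2}r^{-\kappa}$, we have $re_0\theta=w^{\kappa/2}-\gamma\theta U=\Gamma\Theta$ and $r\pa_r\theta=-z\Theta$. This proves \eqref{E:RAYS}. It also shows that $re_0f=\Gamma\dot f$ and $r\pa_rf=-z\dot f$ for every function $f$ of $\theta$. Hence
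\[
r\pa_r\psi=-a,\qquad re_0\psi=\k\Gamma(zb-2v),\qquad \frac mr=\frac{\Gamma^2\Omega(1-\k zv)}{1+\k}.
\]
After multiplication by $r$, both sides of \eqref{E:M1} equal $\k\Gamma(zb-2v)$, and both sides of \eqref{E:M3} equal $\Gamma^2av$. Because $m/r+\k w=\Gamma^2\Omega$, equation \eqref{E:M2} reduces to $b=a-\Omega$. Finally,
\[
r\pa_r(m/r)=-z(U\dot U-\Gamma\dot\Gamma)=zv\,\Gamma^2\Omega=w-m/r,
\]
which is \eqref{E:M4}. We have $m>0$ and $1-2m/r=\Gamma^2(1-v^2)>0$ by admissibility. The homothety is read off from \eqref{E:METRIC}, using $\kappa+\gamma=1$.
\end{proof}

By \eqref{E:RAYS}, the curves $z=-1/\sigma$, $z=-1$ and $z=1$ are, respectively, an ingoing sound ray, an ingoing light ray and an outgoing light ray. The system has the explicit solution
\begin{equation}\label{E:STATIC}
v=b=0,\qquad a=\Omega=\kappa,\qquad\dot z=\gamma .
\end{equation}
This is the singular static solution of \cite{MZ}, with $r^2\rho=m/r=2\k/(1+6\k+\k^2)$.

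\section{The sonic point analysis}\label{S:SONIC}

Near \eqref{E:STATIC} we have $\dot z>0$, so $z$ can serve as the independent variable. We eliminate $\Omega=\kappa(1-\k zv)-(1-\k z^2)b$. Equation \eqref{E:OM} then becomes
\begin{equation}\label{E:B}
(1-\k z^2)\dot b=2\k zb\dot z-\k\kappa(1+zv)\big((1-a)v+zb\big)-\Omega\big(\k zb-(1+2\k+a)v\big).
\end{equation}
Dividing \eqref{E:V} and \eqref{E:B} by $\dot z$ gives a system for $(v,b)$ as functions of $z$. For small $(v,b)$ it is singular only at $z=\pm1/\sigma$.

\begin{proposition}[The analytic curve]\label{P:SONIC}
Let $z_0<-1/\sigma$ and $1<z_1<1/\sigma$. There is a $C^1$ family $\varsigma\mapsto(v_\varsigma,b_\varsigma)$, defined for small $|\varsigma|$, of admissible real-analytic solutions on $[z_0,z_1]$, such that
\[
(v_0,b_0)\equiv0,\qquad \pa_\varsigma(v_\varsigma,b_\varsigma)(z_0)\big|_{\varsigma=0}\ne0 .
\]
\end{proposition}

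\begin{proof}
{\em Step 1. The linearised system.} The linearisation at $v=b=0$ is
\begin{equation}\label{E:LIN}
\gamma\pa_zv=b,\qquad\gamma(1-\k z^2)\pa_zb=2\k(\gamma-\kappa)zb+\kappa(1+3\k)v .
\end{equation}
In this proof let $t=1+\sigma z$, so that $1-\k z^2=t(2-t)$. Then \eqref{E:LIN} gives
\[
t(2-t)v_{tt}+2(1-\eta)(1-t)v_t-\Lambda v=0,\qquad\Lambda=\frac{2(1+\k)(1+3\k)}{(1-\k)^2}.
\]
A power series $v=\sum_{j\ge0}c_jt^j$ solves this equation if and only if
\[
2(j+1)(j+1-\eta)\,c_{j+1}=\Pi(j)\,c_j\quad(j\ge0),\qquad\Pi(j)=j^2+(1-2\eta)j+\Lambda .
\]
The discriminant of $\Pi$ is $(\k^2-42\k-7)/(1-\k)^2<0$, so $\Pi(j)\neq0$ for all $j$.

If $\eta$ is not an integer, then $c_0$ determines the series. If $\eta=N$ is an integer, the relation with $j=N-1$ gives $c_{N-1}=0$. Descending in $j$ gives $c_0=\dots=c_{N-1}=0$, and then $c_N$ determines the series. In both cases the power series solutions of \eqref{E:LIN} form a space of dimension one.

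{\em Step 2. The nonlinear system near $t=0$.} Let $\mathcal A$ be the Banach algebra of real series $\sum c_jt^j$ with $\sum|c_j|<\infty$. Let $\mathcal A^1$ be the space of those with $\sum(1+j)|c_j|<\infty$. The embedding $\mathcal A^1\subset\mathcal A$ is compact. Our system has the form
\[
\Phi(v,b):=\big(v_t-\mathcal F_1(t,v,b),\ tb_t-\mathcal F_2(t,v,b)\big)=0,
\]
where $\mathcal F_1$ and $\mathcal F_2$ are polynomials divided by $\dot z$ and by $(2-t)\dot z$ respectively. These denominators are invertible in $\mathcal A$ for small $(v,b)$. Therefore $\Phi:\mathcal A^1\times\mathcal A^1\to\mathcal A\times\mathcal A$ is smooth near $0$, and $\Phi(0)=0$.

The derivative $D\Phi(0)$ is a compact perturbation of $(v,b)\mapsto(v_t,\,tb_t+b)$. The latter map is onto and has a one-dimensional kernel, so $D\Phi(0)$ is Fredholm of index one. By Step 1 its kernel has dimension at most one. Hence the kernel has dimension exactly one and $D\Phi(0)$ is onto. By the implicit function theorem, $\Phi^{-1}(0)$ is a smooth curve near $0$. Its tangent at $0$ is a nonzero solution of \eqref{E:LIN}.

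{\em Step 3. Extension.} The system is regular on $[z_0,z_1]\setminus\{-1/\sigma\}$. For small $\varsigma$, the solutions from Step 2 therefore extend analytically to $[z_0,z_1]$ and depend smoothly on $\varsigma$. They are admissible because they are close to \eqref{E:STATIC}. Their $\varsigma$-derivative at $\varsigma=0$ is a nonzero analytic solution of \eqref{E:LIN}, so it cannot vanish at the regular point $z_0$.
\end{proof}

\section{The connection to the centre}\label{S:CENTRE}

In the region $z<-1/\sigma$ we introduce
\[
y=z^{-2}\in(0,\k),\qquad V=zv,\qquad\beta=z^2b,
\]
and a new parameter $x$ with $f_x=-z\dot f$. The system \eqref{E:Z}--\eqref{E:ALG} is equivalent to
\begin{equation}\label{E:IN}
\begin{split}
y_x&=2y\big(\gamma+(1+\k\kappa)V+(1-\k)\beta\big),\\
V_x&=-(1+V)\big((1-a)V+\beta\big),\\
\Omega_x&=\Omega\big((1+2\k+a)V-\k\beta\big),
\end{split}
\end{equation}
where
\[
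\beta=\frac{\Omega-\kappa(1-\k V)}{\k-y},\qquad a=\Omega+y\beta .
\]
This vector field is analytic for $y<\k$, and in particular across the invariant plane $y=0$. We need two of its equilibria $(y,V,\Omega)$:
\[
E_0=(0,V_0,0)\ \text{ with }\ V_0=\frac2{1+3\k},\qquad\qquad E_*=(0,0,\kappa).
\]
The line $\{V=0,\ \Omega=\kappa\}$ is invariant and carries the static solution. On it, $y_x=2\gamma y$.

\subsection{Solutions with a regular centre}

\begin{lemma}\label{L:CENTRE}
There are orbits $O_\lambda$ of \eqref{E:IN}, $0\le\lambda\le1$, which for large negative $x$ are analytic functions of $(\lambda e^{2x},e^{2x})$ and satisfy
\[
y=\lambda e^{2x}\big(1+O(e^{2x})\big),\qquad V=V_0+O(e^{2x}),\qquad\Omega=e^{2x}\big(1+O(e^{2x})\big).
\]
For $\lambda>0$ the corresponding spacetime is analytic at $\{r=0,\ \tau<0\}$. On that axis,
\begin{equation}\label{E:D}
\rho\,t^2=\big[(1+\k)(1+V_0)\lambda\big]^{-1},
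\end{equation}
where $t<0$ is proper time measured from $\tau=0$.
\end{lemma}

\begin{proof}
At $E_0$ we have $\beta=-V_0$ and $a=0$. The linearised equations there are $y_x=2y$, $\Omega_x=2\Omega$, and $V_x=-3(V-V_0)$ plus a linear function of $(y,\Omega)$. The unstable manifold is thus an analytic graph over $(y,\Omega)$, and the induced vector field has linear part $2\,\mathrm{Id}$. There are no resonances, so by Poincar\'e's theorem this field is linearised by an analytic map tangent to the identity. This gives the orbits $O_\lambda$. The stated form of $y$ follows from $y_x=(2+O(e^{2x}))y$.

Let $\lambda>0$. The orbit is admissible for large negative $x$. Since $(\log|\theta|)_x=-\gamma$, the quantity $e^{2x}$ is a constant multiple of $r^2|\tau|^{-2/\gamma}$. Using $v=-V\sqrt y$ and the formulas of Lemma~\ref{L:SS}, we see that $U/r$, $(\Gamma-1)/r^2$ and $\rho>0$ are analytic functions of $(\tau,r^2)$ near the axis. Hence $g$, $\rho$ and $u$ are analytic in the Cartesian coordinates associated with $r$.

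On the axis $\rho$ is proportional to $|\tau|^{-2/\gamma}$, so $t=\gamma\tau e^{-\psi}$. For $r>0$ we have $\gamma\tau e^{-\psi}=rz/(\Gamma(1+V))$, and so
\[
\rho\,(\gamma\tau e^{-\psi})^2=\frac{\Omega}{(1+\k)(1+V)y}.
\]
Letting $r\to0$ gives \eqref{E:D}.
\end{proof}

\subsection{The static star}

The orbit $O_0$ lies in $\{y=0\}$ and represents a regular static star. The next lemma is classical \cite{Cha,Co}; we include a proof.

\begin{lemma}\label{L:STAR}
The orbit $O_0$ exists for all $x$, satisfies $\Omega>0$ and $-1<V<V_0$, and tends to $E_*$ as $x\to\infty$. Within the plane $y=0$, the eigenvalues at $E_*$ are $-c_1\pm ic_2$, where
\[
c_1=\frac{1+3\k}{2(1+\k)},\qquad c_2=\frac{\sqrt{7+42\k-\k^2}}{2(1+\k)} .
\]
\end{lemma}

\begin{proof}
On $y=0$ we have
\[
V_x=-(1+V)\Big((1+\kappa)(V-V_0)+\Omega\big(\k^{-1}-V\big)\Big).
\]
The lines $\Omega=0$ and $V=-1$ are invariant. Since $V_0<1/\k$, the unstable direction at $E_0$ with $\Omega>0$ points into $\{V<V_0\}$, and $V_x<0$ on $\{V=V_0,\ \Omega>0\}$. This proves the inequalities for as long as the orbit exists.

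Now put
\[
A=1+\frac{2\Omega(1-\k V)}{1+\k},\qquad\omega=\frac{\Omega(1+V)}{1+\k}.
\]
The inverse map is $\Omega=\frac12(A-1)+\k\omega$, $1+V=(1+\k)\omega/\Omega$. The inequalities become $0<\omega<\frac32(A-1)$, and the system becomes
\[
A_x=AF_1,\quad\omega_x=\omega F_2,\qquad F_1=1-A+2\omega,\quad F_2=2+(1-\k)\omega-\frac{1+3\k}{2\k}(A-1).
\]
Along the orbit $F_2\le2-(\k+\frac1{3\k})\omega$. Hence $\omega$ is bounded, and then so is $A$. In particular the orbit is global.

There are two equilibria in $\{0\le\omega\le\frac32(A-1)\}$. One is the saddle $(1,0)$, whose stable manifold lies in the axis $\omega=0$. The other is $E_*$, where $\omega_*=\kappa/(1+\k)$ and $A_*=1+2\omega_*$. The Jacobian at $E_*$ has trace $-(1+\kappa)$ and determinant $2A_*$, which gives the stated eigenvalues.

Suppose the limit set of the orbit contained the saddle. The orbit is not in the stable manifold, so the limit set would also contain a point $(A,0)$ with $A>1$. The backward orbit of such a point is unbounded, which is impossible. By the Poincar\'e-Bendixson theorem, the limit set is therefore $E_*$ or a periodic orbit in the open quadrant.

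To exclude periodic orbits, multiply the vector field by $A^{l_1-1}\omega^{l_2-1}$. The divergence of the result is
\[
A^{l_1-1}\omega^{l_2-1}\big(l_1F_1+l_2F_2-A+(1-\k)\omega\big).
\]
The linear parts of $F_1$ and $F_2$ are independent, so we can choose $l_1,l_2$ to make the bracket constant. Its value at $E_*$ is $-(1+\kappa)\ne0$, and Dulac's criterion applies.
\end{proof}

\subsection{The spiral}

Choose a real-linear coordinate $\zeta\in\mathbb C$ on the $(V,\Omega-\kappa)$-plane in which the linearisation from Lemma~\ref{L:STAR} is $\zeta_x=(-c_1+ic_2)\zeta$.

\begin{lemma}\label{L:SPIRAL}
There is $y_0\in(0,\k)$ such that, for all small $\lambda>0$, the orbit $O_\lambda$ reaches the plane $y=y_0$ and is admissible until it first does so. The point of arrival $\zeta(\lambda)$ is nonzero and continuous in $\lambda$. As $\lambda\to0^+$ we have $\zeta(\lambda)\to0$, and any continuous branch of $\arg\zeta(\lambda)$ tends to $+\infty$.
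\end{lemma}

\begin{proof}
The line $\zeta=0$ is invariant, so near $E_*$
\[
\zeta_x=(-c_1+ic_2)\zeta+O\big((|\zeta|+y)|\zeta|\big),\qquad y_x=\big(2\gamma+O(|\zeta|)\big)y .
\]
Choose $\delta_0,y_0>0$ so small that, on $\mathcal U=\{|\zeta|\le\delta_0,\ 0\le y\le y_0\}$, we have $|V|<\frac12$, $\Omega>0$ and
\begin{equation}\label{E:RATES}
(\log|\zeta|)_x\le-\frac{c_1}2,\qquad(\arg\zeta)_x\ge\frac{c_2}2,\qquad\gamma y\le y_x\le3\gamma y .
\end{equation}
By Lemma~\ref{L:STAR}, there is $x_0$ at which $0<|\zeta|<\delta_0$ on $O_0$. As $\lambda\to0$, the orbits $O_\lambda$ converge to $O_0$ uniformly on $(-\infty,x_0]$. For small $\lambda>0$ they are therefore admissible on that interval and satisfy $0<y<y_0$ there; recall that $v^2=yV^2$.

By \eqref{E:RATES}, the orbit then stays in $\mathcal U$ until it crosses $y=y_0$ transversally, at a time $x(\lambda)$ which is continuous in $\lambda$. Moreover,
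\[
x(\lambda)-x_0\ge\frac1{3\gamma}\log\frac{y_0}{y(x_0)}\to\infty\qquad\text{as }\lambda\to0^+.
\]
The first two inequalities in \eqref{E:RATES} now give the claims about $\zeta(\lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:SS}]
Apply Proposition~\ref{P:SONIC} with $z_0=-y_0^{-1/2}$ and any $z_1\in(1,1/\sigma)$. At $z=z_0$ the map $(v,b)\mapsto\zeta$ is a linear isomorphism. The solutions $(v_\varsigma,b_\varsigma)$ therefore trace a $C^1$ arc through $\zeta=0$ with nonzero tangent. For small $\varsigma>0$ this arc has the form $\{\varrho e^{i\vartheta(\varrho)}:0<\varrho<\varrho_0\}$, with $\vartheta$ continuous and bounded.

By Lemma~\ref{L:SPIRAL}, the function $\arg\zeta(\lambda)-\vartheta(|\zeta(\lambda)|)$ is continuous for small $\lambda>0$ and tends to $+\infty$ as $\lambda\to0^+$. It thus takes values in $2\pi\mathbb Z$ along a sequence $\lambda_n\downarrow0$. For these parameters $\zeta(\lambda_n)$ lies on the arc. The system is regular at $z_0$, so $O_{\lambda_n}$ continues as one of the solutions of Proposition~\ref{P:SONIC}.

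We obtain an admissible analytic solution running from $z=-\infty$ to $z=z_1>1$. It satisfies $z\le z_0$ on its inner part and $\dot z>0$ on its outer part. Hence it takes each of the values $-1/\sigma$, $-1$ and $1$ exactly once. Lemma~\ref{L:SS} turns it into a spacetime, and Lemma~\ref{L:CENTRE} gives the regular centre and $D_n\uparrow\infty$. The cone $\CH$ is $\{z=1\}=\{\tau=\theta_{\CH}r^\gamma\}$, for a constant $\theta_{\CH}>0$.
\end{proof}

\subsection{Causal structure}\label{SS:CAUSAL}

By \eqref{E:RAYS}, outgoing and ingoing radial light rays satisfy, respectively,
\[
\frac{d\theta}{d\log r}=\frac{\Theta(1-z)}{1+v}\qquad\text{and}\qquad\frac{d\theta}{d\log r}=-\frac{\Theta(1+z)}{1-v}.
\]
For $\tau'<0$ let $C_{\tau'}$ be the outgoing ray from the point $(\tau,r)=(\tau',0)$. Along it $\theta$ increases to $\theta_{\CH}$ as $r\to\infty$. By scaling, $C_{\tau'}$ converges to $\CH$ from below as $\tau'\to0^-$.

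In the same way, the ingoing rays that reach the axis at times $\tau'\to0^-$ converge to $\mathcal N=\{z=-1\}$. An ingoing ray through a point of $\CH$ approaches $z=-1$ in the past, and so meets every $C_{\tau'}$.

Consider the region bounded by the axis, one cone $C_{\tau'}$, one such ingoing ray, and $\CH$. Choose the coordinate $q$ along $C_{\tau'}$ so that it equals $-1$ at the vertex, $0$ on $\mathcal N$, and $1$ on the bounding ingoing ray. Define $p$ by requiring $p=q$ on the axis. Since $(e_0+e_1)r=\Gamma(1+v)>0$, the conditions of Definition~\ref{D:VIS} hold. Thus every solution of Theorem~\ref{T:SS} has a visible implosion.

\section{Asymptotic flattening of the self-similar profile}\label{S:FLAT}

Fix one of the profiles and a number $\alpha>3$. In this section $x=\log r$.

\subsection{Diagonal form of the equations}

We use the unknowns $\psi$, $\chi=\log(U+\Gamma)$ and $\mu=2m/r$, and write $w=r^2\rho$. Then
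\[
2U=e^\chi-(1-\mu)e^{-\chi},\qquad2\Gamma=e^\chi+(1-\mu)e^{-\chi},
\]
so $\Gamma>|U|$ whenever $\mu<1$. With $X_j=r(e_0+j\sigma e_1)$ for $j\in\{0,\pm1\}$, consider the system
\begin{equation}\label{E:DIAG}
\begin{split}
X_{\pm1}\Big(\chi\pm\frac\psi\sigma\Big)&=-e^{-\chi}\Big(\frac\mu2+\k w\Big)\pm\sigma\Big(e^{-\chi}\Big(\frac\mu2-w\Big)-2U\Big),\\
X_0\mu&=-(\mu+2\k w)U .
\end{split}
\end{equation}

\begin{lemma}\label{L:CONSTRAINT}
Assume $\mu<1$, and let $\mathcal C=\pa_rm-r^2\rho$. Then \eqref{E:M1}--\eqref{E:M4} hold if and only if \eqref{E:DIAG} holds and $\mathcal C=0$. Every smooth solution of \eqref{E:DIAG} satisfies
\begin{equation}\label{E:PROP}
e_0\mathcal C=\big(U\pa_r\psi-\pa_rU-(1+\k)r\rho e^{-\chi}\big)\mathcal C .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal E_2$ and $\mathcal E_3$ denote the left side minus the right side in \eqref{E:M2} and \eqref{E:M3}. The sum of the first two equations in \eqref{E:DIAG} says that $\mathcal E_2+\mathcal E_3=0$. The third equation is \eqref{E:M5}, which says that $U\mathcal E_2-\Gamma\mathcal E_3=0$. Together they are equivalent to $\mathcal E_2=\mathcal E_3=0$.

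We have $\pa_rU=e_1\chi+e^{-\chi}(r\rho-m/r^2+\mathcal C/r)$. The difference of the first two equations is therefore
\[
e_0\psi=-\k(\pa_rU+2U/r)+\k e^{-\chi}\mathcal C/r .
\]
This proves the equivalence. It also gives
\[
e_0(r^2\rho)=-2\k r\rho U-(1+\k)r^2\rho\,\pa_rU+(1+\k)r\rho e^{-\chi}\mathcal C .
\]
On the other hand, differentiating \eqref{E:M5} in $r$ gives
\[
e_0\pa_rm=-2\k r\rho U-\k r^2\rho\,\pa_rU-(\pa_rU)\pa_rm+U(\pa_r\psi)\,\mathcal C .
\]
Subtracting yields \eqref{E:PROP}.
\end{proof}

\subsection{Data on the Cauchy horizon}

On $\CH$ the profile has constant values $\chi_{\CH}$, $w_{\CH}>0$ and $\mu_{\CH}\in(0,1)$. Choose smooth functions $\chi_0(x)$ and $0<w_0(x)\le w_{\CH}$ with
\[
(\chi_0,w_0)=(\chi_{\CH},w_{\CH})\ \text{ for }x\le0,\qquad(\chi_0,w_0)=(0,e^{(2-\alpha)x})\ \text{ for large }x .
\]
Along an outgoing ray, \eqref{E:M4} and \eqref{E:M5} require $(e_0+e_1)m=r^2\rho(\Gamma-\k U)$. We therefore define $\mu_0$ by
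\begin{equation}\label{E:MU0}
\mu_0'=-\mu_0+w_0\big(1-\k+(1+\k)(1-\mu_0)e^{-2\chi_0}\big),\qquad\mu_0(0)=\mu_{\CH}.
\end{equation}
The profile satisfies this equation, so $\mu_0=\mu_{\CH}$ for $x\le0$, and $(1-\k)w_{\CH}<\mu_{\CH}<1$. Consequently the right side of \eqref{E:MU0} is negative at $\mu_0=1$. It is positive at $\mu_0=0$, so $0<\mu_0<1$ everywhere. Since $\alpha>3$, the function $\mu_0$ and all its derivatives are $O(e^{-x})$ as $x\to\infty$.

Put $\psi_0=\frac\kappa2\log w_0-\kappa x$. Define $\tau_0(r)$ by $\tau_0(0)=0$ and $d\tau_0/dr=e^{\psi_0-\chi_0}$. Then $\tau_0=\theta_{\CH}r^\gamma$ for $r\le1$. From now on $\CH$ denotes the curve $\tau=\tau_0(r)$, $r>0$. We prescribe $(\chi,\psi,\mu)=(\chi_0,\psi_0,\mu_0)$ on it, which makes it an outgoing null ray.

We use the coordinates $x$ and
\[
s=\frac{\tau_0(r)-\tau}{re^{\psi_0}},
\]
so that $\CH=\{s=0\}$ and its past is $\{s>0\}$. For $x\le0$, $s$ is a function of $\theta$ alone. With $\hat\psi=\psi-\psi_0$ we find
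\[
X_j=-N_j\pa_s+c_j\pa_x,\qquad c_j=U+j\sigma\Gamma,\qquad N_j=e^{\hat\psi}-c_j\big(e^{-\chi_0}-s(1+\psi_0')\big),
\]
and $w=w_0e^{2\hat\psi/\kappa}$. On the data,
\begin{equation}\label{E:NONCHAR}
N_j=(1-j\sigma)\Gamma e^{-\chi}\ge\tfrac12(1-\sigma)>0 .
\end{equation}
Let
\[
\vv=\big(\chi+\hat\psi/\sigma,\ \chi-\hat\psi/\sigma,\ \mu,\ \chi_0,\ \psi_0',\ w_0\big),
\]
where the last three components are treated as unknowns with zero $s$-derivative. Then \eqref{E:DIAG} takes the form
\begin{equation}\label{E:HYP}
\pa_s\vv+\mathbf A(s,\vv)\pa_x\vv=\mathbf F(s,\vv),
\end{equation}
with $\mathbf A$ real and diagonal. Both $\mathbf A$ and $\mathbf F$ are smooth on the open set $\mathcal G$ where all $N_j>0$. The datum $\vv_0$ is constant for $x\le0$. As $x\to\infty$ it converges exponentially, with all derivatives, to
\[
\vv_\infty=(0,0,0,0,-\alpha_1,0),\qquad\alpha_1=\kappa\alpha/2 .
\]

We use three standard facts about symmetric hyperbolic systems such as \eqref{E:HYP}; see \cite{Ka} and \cite[Chapter 2]{Ma}. Call a function \emph{regular} if it is smooth and bounded together with all its derivatives.
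\begin{enumerate}
\item[(H1)] A regular datum whose range lies in a compact subset of $\mathcal G\cap\{s=0\}$ gives a regular solution on $|s|\le\delta$, for some $\delta>0$.
\item[(H2)] Let two regular solutions have characteristic speeds bounded by $c$. If their data agree on a half-line, then the solutions agree at all points whose $x$-distance from the complement of that half-line is at least $c|s|$.
\item[(H3)] Let $\bar\vv(s)$ be an $x$-independent solution on $[0,S]$. Suppose a datum differs from $\bar\vv(0)$ by an element of $\bigcap_kH^k(\R)$ which is small in $H^2(\R)$. Then it gives a regular solution on $[0,S]$. This solution converges uniformly to $\bar\vv$ as that $H^2$ norm tends to zero.
\end{enumerate}

\subsection{The limiting flow}

\begin{lemma}\label{L:MINK}
The $x$-independent solution $\bar\vv$ of \eqref{E:HYP} with datum $\vv_\infty$ exists on an interval $[0,S]$ with the following property. There is a decreasing diffeomorphism $Z:[0,S]\to[-\frac12,1]$ such that, for this solution,
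\begin{equation}\label{E:MINK}
r(e_0\pm e_1)Z=e^{\pm\chi}(1\mp Z),\qquad r(e_0\pm e_1)x=\pm e^{\pm\chi},\qquad r(\nabla r)Z=-Z .
\end{equation}
Here $\nabla r=\Gamma e_1-Ue_0$ is the gradient of $r$.
\end{lemma}

\begin{proof}
We work on Minkowski space with coordinates $(t,r)$, and set
\[
Z=t/r,\qquad e_0=\cosh\chi\,\pa_t+\sinh\chi\,\pa_r,\qquad e_1=\sinh\chi\,\pa_t+\cosh\chi\,\pa_r .
\]
Then \eqref{E:MINK} is immediate. We look for a solution of \eqref{E:DIAG} with $\mu=w=0$, of the form $\chi=\chi(Z)$ and $\psi=\hat\psi(Z)-\alpha_1\log r$. With $d_j=\cosh\chi+j\sigma\sinh\chi$ we have $X_jZ=d_j-c_jZ$, and the equations become
\[
(d_{\pm1}-c_{\pm1}Z)\frac d{dZ}\Big(\chi\pm\frac{\hat\psi}\sigma\Big)=\pm\frac{\alpha_1}\sigma c_{\pm1}\mp2\sigma\sinh\chi,\qquad\chi(1)=\hat\psi(1)=0 .
\]
At $Z=1$ the coefficient on the left is $1\mp\sigma>0$, so there is a local solution. Since $|c_j|<d_j$, that coefficient is at least $(1-|Z|)d_{\pm1}$ for $|Z|<1$. Since $d_{\pm1}\ge(1-\sigma)\cosh\chi$, the right side is bounded by a constant times $d_{\pm1}$. The solution therefore extends to $-1<Z\le1$.

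The sum of the two equations is $e_0\chi+e_1\psi=0$. This says that the form $e^\psi(\cosh\chi\,dt-\sinh\chi\,dr)$ is closed; call its potential $\tau$. In the coordinates $(\tau,r)$ the frame is $e_0=e^\psi\pa_\tau+U\pa_r$, $e_1=\Gamma\pa_r$. On the cone $t=r$ we have $d\tau/dr=r^{-\alpha_1}$. The coordinate $s$ associated with that cone and with $\psi_0=-\alpha_1x$ is
\[
s=\int_Z^1e^{\hat\psi}\cosh\chi\,dZ' .
\]
It is a decreasing function of $Z$, and $N_j=-X_js=e^{\hat\psi}\cosh\chi\,(d_j-c_jZ)>0$. We have thus found $\bar\vv$. Let $S$ be the value of $s$ at $Z=-\frac12$.
\end{proof}

\subsection{The flattened spacetime}

\begin{proposition}\label{P:FLAT}
There are $\delta\in(0,S)$ and $x_1>0$, and a smooth solution of \eqref{E:EE}--\eqref{E:EOS} of the form \eqref{E:METRIC}, on the domain
\[
\mathcal D=\big(\{r\le e^{-1},\ \tau\le\tau_0(r)\}\setminus\{\SO\}\big)\ \cup\ \{|s|\le\delta\}\ \cup\ \{x\ge x_1,\ 0\le s\le S\}.
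\]
The solution satisfies $\mu<1$ and equals the self-similar profile for $r\le e^{-1}$. On the last two sets $\vv$ is regular and $1-\mu$ is bounded away from zero. On the last set,
\begin{enumerate}
\item[(B1)] both $e_0+e_1$ and $\nabla r$ strictly decrease $s$ at the points where $s=S$;
\item[(B2)] both $e_0+e_1$ and $e_0-e_1$ strictly increase the function $x+4Z(s)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{E:NONCHAR} and (H1), the datum $\vv_0$ gives a regular solution on $|s|\le\delta$. For small $\delta$ it satisfies $\sup\mu<1$. The profile is an $x$-independent solution of \eqref{E:HYP} whose datum equals $\vv_0$ for $x\le0$. By (H2), after decreasing $\delta$, the two solutions agree for $x\le-1$.

Next, use a translate of a fixed cut-off function to obtain a datum equal to $\vv_\infty$ for $x\le X-1$ and to $\vv_0$ for $x\ge X$. It tends to $\vv_\infty$ in $H^2$ as $X\to\infty$. By (H3) and Lemma~\ref{L:MINK}, for large $X>0$ it gives a regular solution on $[0,S]$ which is as close to $\bar\vv$ as we wish. In particular $|\mu|<\frac12$.

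Properties (B1) and (B2) hold for $\bar\vv$ by \eqref{E:MINK}. They are strict inequalities between continuous functions of $(s,\vv)$, so they persist for large $X$. Let $c$ bound the characteristic speeds of both solutions, and put $x_1=X+cS$. By (H2), the two solutions agree on $\{0\le s\le\delta,\ x\ge x_1\}$.

On $s=0$, equations \eqref{E:MU0} and \eqref{E:M5} give $\mathcal C=0$. Each point of the last two sets is joined to $s=0$ by an integral curve of $e_0$, and for the last set this curve stays in $\{x\ge X\}$. Hence $\mathcal C=0$ by \eqref{E:PROP}. Lemmas~\ref{L:CONSTRAINT} and~\ref{L:MS} complete the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{T:MAIN}}

{\em Step 1. The outgoing cones.} Let $C_{\tau'}$ be the outgoing ray from $(\tau',0)$ in $\mathcal D$. By Section~\ref{SS:CAUSAL} and continuous dependence, if $\tau'<0$ is close to $0$ then $C_{\tau'}$ satisfies $0<s<\delta$ for $-1\le x\le x_1$. It cannot meet the ray $\CH$, and by (B1) it cannot reach $s=S$. It therefore exists for all $r$. As $\tau'\to0^-$ these rays converge to $\CH\cup\{\SO\}$, locally uniformly in $r$. Fix one of them, $C=C_{\tau_*}$.

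{\em Step 2. The initial surface.} Let $\varphi:[0,\infty)\to(0,1]$ be a smooth function of $r$, equal to $1$ near $r=0$ and for large $r$. Set
\[
Y=(1-\varphi)(e_0+e_1)+\varphi\nabla r .
\]
Then
\[
Yr=(1-\varphi)e^\chi+\varphi(1-\mu)>0,\qquad g(Y,Y)=2\varphi(1-\varphi)e^\chi+\varphi^2(1-\mu)>0 .
\]
Let $\Sigma=\{\tau=f(r)\}$ be the integral curve of $Y$ from $(\tau_*,0)$. Choose $\varphi$ small in $L^1(0,e^{x_1})$. By Gr\"onwall's inequality, $\Sigma$ then stays close to $C$ for $x\le x_1$, and in particular satisfies $0<s<\delta$ for $-1\le x\le x_1$.

For $x\ge x_1$ it remains in $0<s<S$. Indeed, $Ys<0$ at $s=S$ by (B1), while $rYs=\varphi\Gamma>0$ at $s=0$. So $f$ is defined for all $r\geq0$. Near $r=0$ it solves $f'=-Ue^\psi/(1-\mu)$, whose right side is odd in $r$. Hence $f$ is a smooth even function there, and $\Sigma$ is a smooth spacelike hypersurface diffeomorphic to $\R^3$. We take the data induced on $\Sigma$.

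{\em Step 3. Asymptotic flatness.} For large $r$, the surface $\Sigma$ is tangent to $\nabla r$. Its metric is therefore $(1-\mu)^{-1}dr^2+r^2g_{\mathbb S^2}$. Along $\Sigma$, the derivative $ds/dx$ is a smooth function of $(s,\vv)$. So the restriction of $\vv$ to this end of $\Sigma$ is a regular function of $x$. Thus $\rho=r^{-\alpha}e^{2\hat\psi/\kappa}=O(r^{-\alpha})$, and the same bound holds for all $r\pa_r$-derivatives.

By \eqref{E:M4} and \eqref{E:M5}, the mass increases along all of $\Sigma$, and for large $r$
\[
\frac{dm}{dr}=\frac{r^2\rho\,(\Gamma^2+\k U^2)}{1-\mu}=O(r^{2-\alpha}).
\]
Let $\mathbf n$ be the unit normal and $\mathbf e$ the unit radial tangent of $\Sigma$. Since $\mathbf nr=0$ for large $r$, the second fundamental form has only its $\mathbf e\mathbf e$ component there. By \eqref{E:HESS}, this component is $\pm r(1-\mu)^{-1/2}T(\mathbf n,\mathbf e)=O(r^{1-\alpha})$. The differentiated bounds follow in the same way. This proves (a).

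{\em Step 4. The maximal development.} Let
\[
\mathcal M=\{f(r)\le\tau<\tau_0(r)\}\subset\mathcal D .
\]
A past-directed causal curve in $\mathcal M$ stays below some cone $C_{\tau'}$. By (B2) and the boundedness of $Z$, the radius is bounded along it. It is thus confined to a compact subset of $\mathcal M$, on which $\tau$ has timelike gradient. If it is inextendible, it must end on $\Sigma$. Hence $\mathcal M$ is a globally hyperbolic future development of the data.

Suppose that $\mathcal M$ is a proper subset of a larger such development $\mathcal M'$. Then there is a future-directed timelike curve $\mathfrak c:[0,1]\to\mathcal M'$ with $\mathfrak c([0,1))\subset\mathcal M$ and $\mathfrak c(1)\notin\mathcal M$. The set $\mathcal J=J^-(\mathfrak c(1))\cap J^+(\Sigma)$ is compact.

If $r$ is unbounded on $\mathfrak c([0,1))$, follow the ingoing rays from the curve into the past. The radius increases along them, so $\mathcal J$ contains an unbounded subset of $\Sigma$. This is impossible. If $r$ is bounded, then the curve passes above every $C_{\tau'}$, because it leaves every compact subset of $\mathcal M$. In that case $\mathcal J$ contains the whole axis $\tau_*\le\tau<0$, on which $\rho$ is unbounded. This is also impossible.

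Therefore $\mathcal M$ is the maximal future development. Proposition~\ref{P:FLAT} now gives (b), as well as the smooth extension across $\CH$.

{\em Step 5. Incompleteness of null infinity.} Consider the closed region between $C$ and $\CH$, with $r\ge1$. Let $\mathfrak u$ be the function which is constant on outgoing rays and equals $\tau$ on $r=1$. It is bounded. The field $L=-\nabla\mathfrak u$ is null and geodesic, and $Lr$ is bounded above and below by positive constants on $r=1$. By \eqref{E:HESS}, along each outgoing ray
\[
\frac d{dr}\log Lr=-(1+\k)\,r\rho\,e^{-2\chi}=O(r^{1-\alpha}),
\]
uniformly in $\mathfrak u$. Hence $Lr$ is bounded above and below by positive constants throughout the region. In particular $C$ is future complete.

Let $\uL$ be the ingoing null field with $g(L,\uL)=-1$. Then $\uL\mathfrak u=1$ and $\uL r=-(1-\mu)/(2Lr)$, so
\[
-K_0\le\uL r\le-K_0^{-1}
\]
for some constant $K_0$. An ingoing ray which starts on $C$ at large radius therefore reaches $\CH$ after its radius has dropped by at most $K_0\operatorname{osc}\mathfrak u$.

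Parametrise this ray affinely, with initial velocity $\uL$. By \eqref{E:HESS}, $r$ is a concave function of the parameter, and its initial slope is at most $-K_0^{-1}$. The affine length of the ray in $\mathcal M$ is thus at most $K_0^2\operatorname{osc}\mathfrak u$, whatever the starting point. This proves (c). \hfill$\Box$

\section{The stiff fluid}\label{S:STIFF}

Let $\k=1$. The notation in this section is independent of Sections~\ref{S:FORM}--\ref{S:FLAT}, except that we still write $\mu=2m/r$.

\subsection{The equations in double-null gauge}

In radial symmetry the Euler equations imply that $\sqrt{2\rho}\,u^\flat$ is closed. We write $d\phi=-\sqrt{2\rho}\,u^\flat$. Then $T$ is the energy-momentum tensor of the massless scalar field $\phi$, and $\Box_g\phi=0$. Since $u$ is timelike,
\begin{equation}\label{E:MONO}
\pa_p\phi>0,\qquad\pa_q\phi>0 .
\end{equation}
Assume $\pa_qr>0$, and put
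\[
\lambda=\pa_qr,\qquad\nu=-\pa_pr,\qquad D=\lambda^{-1}\pa_q,\qquad F=D\phi .
\]
On each outgoing cone $2Dm=(1-\mu)r^2F^2$, and $m=0$ at the vertex. It follows that $m\ge0$ and $r-2m>0$ for $r>0$. Hence $0\le\mu<1$, and so $\nu>0$.

With $G=\nu^{-1}\pa_p\phi$ and $B=\dfrac{\mu\nu}{(1-\mu)r}\ge0$, the Einstein-scalar field equations give (see \cite{Ch93})
\begin{gather}
\pa_p\lambda=-B\lambda,\qquad\pa_q\nu=B\lambda,\label{E:S1}\\
\pa_p(r\pa_q\phi)=-\lambda\,\pa_p\phi,\qquad\pa_q(r\pa_p\phi)=\nu\,\pa_q\phi,\label{E:S2}\\
2Dm=(1-\mu)r^2F^2,\qquad2\pa_pm=-(1-\mu)r^2G^2\nu,\label{E:S3}\\
\pa_p\log\frac\lambda{1-\mu}=-rG\,\pa_p\phi,\qquad D\log\frac\nu{1-\mu}=rF^2.\label{E:S4}
\end{gather}
The density is $\rho=\frac12(1-\mu)FG$. By \eqref{E:S1}, $\lambda$ is non-increasing in $p$ and $\nu$ is non-decreasing in $q$.

\subsection{Proof of Theorem~\ref{T:SHARP}}

For $\k<1$, a visible implosion was exhibited in Section~\ref{SS:CAUSAL}. Let $\k=1$, and assume condition (i) of Definition~\ref{D:VIS}. We show that $\rho$ is bounded in $\mathcal Q\cap\{q\le0\}$.

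{\em Step 1. The potential is bounded.} We have $r(p,0)\le\int_p^0\lambda(-1,q)\,dq\to0$ as $p\to0^-$. By (i), the integral $\int_0^1\lambda(p,q)\,dq$ is therefore bounded away from zero. By monotone convergence, there are $q_*\in(0,1]$ and $c>0$ such that $\lambda(p,q_*)\ge c$ for all $p<0$. Integrating the first equation of \eqref{E:S2} and using \eqref{E:MONO}, we obtain
\[
c\,\big(\phi(p,q_*)-\phi(-1,q_*)\big)\le\int_{-1}^p(\lambda\,\pa_p\phi)(p',q_*)\,dp'\le(r\pa_q\phi)(-1,q_*).
\]
Since $\phi$ increases in $q$, it is bounded above in $\{q\le q_*\}$. In particular, the increasing function $p\mapsto\phi(p,p)$ has a finite limit as $p\to0^-$.

On the triangle $\mathcal T=\{p_0\le p\le q<0\}$ we have $\phi(p_0,p_0)\le\phi(p,q)\le\phi(q,q)$. We can thus fix $p_0<0$ such that the oscillation of $\phi$ on $\mathcal T$ is at most $\delta=\frac1{10}$.

{\em Step 2. Scale-invariant bounds on $\mathcal T$.} Integrate \eqref{E:S2} from the centre:
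\[
(r\lambda F)(p,q)=\int_p^q(\lambda\,\pa_p\phi)(p',q)\,dp',\qquad(r\nu G)(p,q)=\int_p^q(\nu\,\pa_q\phi)(p,q')\,dq' .
\]
The monotonicity of $\lambda$ and $\nu$ gives
\begin{equation}\label{E:SMALL}
0<rF\le\delta,\qquad0<rG\le\delta,\qquad G(p,q)\le\sup_{p\le q'\le q}F(p,q').
\end{equation}
By \eqref{E:S3}, it follows that $\mu\le\delta^2$. Then \eqref{E:S1} and \eqref{E:S4} yield
\begin{equation}\label{E:BLUE}
\int_{p_0}^pB(p',q)\,dp'=\log\frac{\lambda(p_0,q)}{\lambda(p,q)}\le\delta^2-\log(1-\delta^2)\le3\delta^2 .
\end{equation}

{\em Step 3. The density is bounded.} Let $K=D^2(r\phi)=2F+rDF$. Since $D(r^2F)=rK$, we have $F\le\frac12\sup|K|$, where the supremum is taken along the outgoing cone between the vertex and the given point. From \eqref{E:S1} and \eqref{E:S2},
\[
\pa_pD(r\phi)=BrF=\frac\nu{1-\mu}\,\mu F,\qquad[\pa_p,D]=BD .
\]
We apply $D$ to the first identity. Using \eqref{E:S4} and $D\mu=(1-\mu)rF^2-\mu/r$, we find
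\begin{equation}\label{E:K}
\pa_pK=B(2K-3F)+\frac{\nu rF^3}{1-\mu}.
\end{equation}

Fix $q_1\in(p_0,0)$, and let $\mathcal K$ be the maximum of $|K|$ on the compact set $\mathcal T\cap\{q\le q_1\}$. Let $\mathcal K_0=\max_{p_0\le q\le0}|K(p_0,q)|$, which does not depend on $q_1$. On that set $F\le\frac12\mathcal K$ and $F\le\delta/r$. Integrate \eqref{E:K} from $p_0$ along ingoing rays, on which $\nu\,dp=-dr$. By \eqref{E:BLUE},
\[
\mathcal K\le\mathcal K_0+\frac{21}2\delta^2\mathcal K+\frac43\int_0^\infty r\min\{\mathcal K,\delta/r\}^3\,dr=\mathcal K_0+\frac{25}2\delta^2\mathcal K .
\]
Hence $\mathcal K\le2\mathcal K_0$ for every $q_1$. By \eqref{E:SMALL}, both $F$ and $G$ are at most $\mathcal K_0$ on $\mathcal T$, and so $\rho\le\frac12\mathcal K_0^2$ there. The bound extends to $q=0$ by continuity. The remaining set $\{-1\le p\le p_0,\ p\le q\le0\}$ is compact. Thus condition (ii) fails. \hfill$\Box$

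\subsection{Completeness of null infinity}

The following consequence uses the standard argument for completeness of null infinity in radial symmetry; compare \cite{Da}.

\begin{corollary}\label{C:STIFF}
Let $\k=1$, and consider a smooth radially symmetric solution with $\rho>0$ on $\{-1\le p<0,\ q\ge p\}$, with regular centre $\{p=q\}$. Suppose that $r\to\infty$ along every outgoing cone, that $m\le M$ on the cone $C=\{p=-1\}$, and that $\rho$ is unbounded in $\{q\le0\}$. Then the affine lengths of the normalised ingoing null geodesics from $C$ tend to infinity as $r\to\infty$ on $C$. That is, future null infinity is complete.
\end{corollary}

\begin{proof}
The radius is concave in the affine parameter along outgoing cones, and it is unbounded on each. Hence $\lambda>0$. By \eqref{E:S3}, $m\le M$ everywhere. The proof of Theorem~\ref{T:SHARP} applies with $q=1$ replaced by any $q>0$. It shows that $\inf_pr(p,q)=0$ for every $q>0$.

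The derivative of $r$ in an affine parameter is proportional to $(1-\mu)/\nu$ along an outgoing ray, and to $(1-\mu)/\lambda$ along an ingoing ray. By \eqref{E:S3} and \eqref{E:S4}, in $\{r\ge4M\}$ the logarithm of this derivative varies along the ray by at most
\[
\int\frac{2\,|dm|}{r(1-\mu)}\le1 .
\]
So $Lr$ is bounded below on the far part of $C$, and $|\uL r|=(1-\mu)/(2Lr)$ is bounded above there. The rate of decrease of $r$ along the ingoing geodesics then stays uniformly bounded until they reach $r=4M$. Their affine length is therefore at least a fixed positive multiple of $r(-1,q)-4M$.
\end{proof}

\end{document}
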